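\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\HH{\mathbb{H}}
\def\U{\mathcal{U}}\def\cS{\mathcal{S}}\def\T{\mathcal{T}}\def\Q{\mathcal{Q}}
\def\E{\mathcal{E}}\def\F{\mathcal{F}}
\def\eps{\varepsilon}\def\hL{\hat L}\def\ab{\bar\alpha}
\def\<{\langle}\def\>{\rangle}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\anc}{anc}

\title[Sharp thresholds for critical cellular automata]{Sharp thresholds for two-dimensional critical cellular automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

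\begin{document}

\begin{abstract}
Bollob\'as, Duminil-Copin, Morris and Smith determined, up to a constant factor, the critical probability of every critical bootstrap percolation model in two dimensions. So far the leading constant has been found only for symmetric balanced models satisfying a condition called voracity, and for a few unbalanced examples.

We find it for all voracious balanced models. No symmetry is assumed, and there may be infinitely many stable directions. We also find it for a general class of unbalanced models, which includes every critical threshold model whose neighbourhood is an oblong rectangle.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Bootstrap percolation is one of the few settings in which a universality picture has been established for all local rules at once. In two dimensions, the order of magnitude of the threshold is known for every critical rule. In this paper we determine its leading constant, for classes of rules that need not have any symmetry.

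An \emph{update family} $\U$ is a finite collection of finite non-empty subsets of $\Z^2\setminus\{0\}$, called \emph{rules}. Starting from a set $A_0=A$ of \emph{infected} sites in $\Z^2$ or in the torus $\Z_n^2$, put
\[
A_{t+1}=A_t\cup\{x: x+X\subset A_t\text{ for some }X\in\U\}.
\]
The \emph{closure} of $A$ is $[A]=\bigcup_tA_t$, and $A$ is \emph{closed} if $[A]=A$. Let $A$ contain each site independently with probability $p$. We write $p_c(\Z_n^2,\U)$ for the infimum of those $p$ for which $[A]=\Z_n^2$ with probability at least $1/2$, and $\tau$ for the time at which the origin of $\Z^2$ is infected.

A direction $u$ is \emph{stable} if the half-plane $\HH_u=\{x\in\Z^2:\<x,u\><0\}$ is closed, and $\cS$ denotes the set of stable directions. Following Bollob\'as, Smith and Uzzell~\cite{BSU}, we call $\U$ \emph{critical} if every open semicircle meets $\cS$ and some semicircle meets it in a finite set. The next definition is equivalent to the one in~\cite{BDMS}.

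\begin{definition}
For a rational stable direction $u$, let $\ab(u)$ be the least size of a set $Z$ for which $[\HH_u\cup Z]\setminus\HH_u$ is infinite. The \emph{difficulty} $\alpha(u)$ of a direction is $0$ if $u\notin\cS$, is $\ab(u)$ if $u$ is an isolated point of $\cS$, and is $\infty$ otherwise. The difficulty $\alpha$ of $\U$ is the minimum, over open semicircles, of the largest difficulty in the semicircle. A critical family is \emph{balanced} if some closed semicircle contains no direction of difficulty greater than $\alpha$, and \emph{unbalanced} otherwise.
\end{definition}

The universality theorem of Bollob\'as, Duminil-Copin, Morris and Smith~\cite[Theorem~1.4]{BDMS} states that
\begin{equation}\label{eq:BDMS}
p_c(\Z_n^2,\U)^\alpha=\Theta\Big(\frac1{\log n}\Big)\qquad\text{or}\qquad p_c(\Z_n^2,\U)^\alpha=\Theta\Big(\frac{(\log\log n)^2}{\log n}\Big),
\end{equation}
according to whether the critical family $\U$ is balanced or unbalanced. Its authors raised the problem of replacing $\Theta(\cdot)$ by a sharp constant.

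The first such constant was found by Holroyd~\cite{Hol} for the two-neighbour model, sharpening the result of Aizenman and Lebowitz~\cite{AL}; far more precise estimates are now known for that model~\cite{HT}. The most general result to date is due to Duminil-Copin and Hartarsky~\cite{DH}, and builds on earlier work of Duminil-Copin and Holroyd. It gives a sharp threshold for balanced families that are symmetric (that is, $X\in\U$ implies $-X\in\U$) and voracious. Among unbalanced families, sharp thresholds appear to be known only for the anisotropic model~\cite{DvE,DEH}, the Duarte model~\cite{Duarte}, and their close variants.

The notion of voracity goes back to Gravner and Griffeath~\cite{GG}. Our version is slightly weaker than that of~\cite{DH}, where the condition is imposed on all stable directions. (The word has a different meaning in~\cite{BDMS}.) Write $\ell_u=\{x\in\Z^2:\<x,u\>=0\}$.

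\begin{definition}
Let $\alpha(u)=\alpha$. A \emph{helping set} for $\HH_u$ is a set $Z$ of $\alpha$ sites such that $[\HH_u\cup Z]\setminus\HH_u$ is infinite. The family $\U$ is \emph{voracious} if $\ell_u\subset[\HH_u\cup Z]$ for all such $u$ and $Z$.
\end{definition}

For unbalanced families we also need a condition on growth in the two hardest directions, which we call \emph{regularity} (Definition~\ref{de:unbal}). It holds, for example, if a half-plane facing either of these directions gains a whole line whenever it helps to infect a single site. Our main result is as follows.

\begin{theorem}\label{th:main}
Let $\U$ be a voracious critical update family.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If\/ $\U$ is balanced, then
\[
p_c(\Z_n^2,\U)=\bigg(\frac{\lambda+o(1)}{2\log n}\bigg)^{1/\alpha},
\]
where $\lambda\in(0,\infty)$ is given by Definition~\ref{de:bal}.
\item If\/ $\U$ is unbalanced, has finitely many stable directions, and is regular, then
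\[
p_c(\Z_n^2,\U)=\bigg(\frac{(\lambda+o(1))(\log\log n)^2}{2\alpha^2\log n}\bigg)^{1/\alpha},
\]
where $\lambda\in(0,\infty)$ is given by Definition~\ref{de:unbal}.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:time}
As $p\to0$, the quantity $p^\alpha\log\tau$ in case \textup{(i)}, and $p^\alpha(\log(1/p))^{-2}\log\tau$ in case \textup{(ii)}, converges in probability to $\lambda/2$.
\end{theorem}

Part (i) contains the theorem of~\cite{DH}. It also covers non-symmetric families, including those with directions of difficulty greater than $\alpha$ or whole arcs of stable directions, whose droplets are confined to a cone. As far as we know, part (ii) is the first sharp threshold for a general class of unbalanced families. Here is a concrete case.

\begin{cor}\label{co:rect}
Let $a>b\ge1$, and let a site become infected when at least $\theta$ sites are infected in the translate of $[-a,a]\times[-b,b]$ centred on it. Then Theorem~\ref{th:main}\textup{(ii)} applies for every critical threshold $\theta=2ab+a+\alpha$, where $1\le\alpha\le b$. When $\alpha=1$,
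\[
\lambda=\frac1{2(b+1)}\bigg(\sum_{|i|\le a/b}\frac{2(a-b)-1}{a+|i|b+1}+\frac{(a-b-1)^2}{a+1}\bigg).
\]
\end{cor}

Thus threshold $7$ in a $5\times3$ neighbourhood gives $p_c\sim\frac{37}{240}(\log\log n)^2/\log n$. The sum reflects an effect that is absent from the anisotropic and Duarte models. When several directions on the same side have difficulty $\alpha$, a moving front can be stopped by a polygonal barrier whose sides are found independently of one another.

The lower bounds in Theorems~\ref{th:main} and~\ref{th:time} do not use voracity, so in (i) they hold for every balanced family. Without regularity, we obtain the bounds in (ii) with explicit constants $\lambda^-\le\lambda^+$. We do not, however, prove a sharp threshold for every critical family.

In Section~\ref{se:outline} we outline the proof and define the constants. Section~\ref{se:growth} prepares for the upper bounds, which are proved in Sections~\ref{se:upbal} and~\ref{se:upunbal}. Section~\ref{se:span} prepares for the lower bounds, which are proved in Sections~\ref{se:lowbal} and~\ref{se:lowunbal}. We finish with examples and open problems.

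\section{Outline of the proof}\label{se:outline}

Throughout, $\U$ is critical, $L=p^{-\alpha}$ and $\hL=L\log(1/p)$. We shall show that a given location starts an unstoppable infection with probability $e^{-(1+o(1))\Phi}$, where $\Phi=\lambda L$ in the balanced case and $\Phi=\lambda\hL\log(1/p)$ in the unbalanced case. The threshold is then at $2\log n=\Phi$.

For balanced families, $\lambda$ is the least cost of growing a polygon on the scale $L$, as in~\cite{Hol,DH}, and the lower bound uses Holroyd's hierarchies. In place of symmetry we use the fact that growth only becomes cheaper when we take a Minkowski sum, or a hull, with another polygon. This allows us to collect all of the errors, including any movement of the sides that ought to stay fixed, into one small initial polygon.

For unbalanced families, a droplet of height $t(s)\hL$ can reach width $p^{-s}$ at negligible cost, but no more. At that width each new row has probability $p^{\psi(s)}$, and so $\lambda=\int\psi\,dt$. This picture generalizes those of~\cite{DvE,Duarte}. Our lower bound needs no hierarchies: it follows a single chain of ancestors of the origin.

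\subsection{Basic facts and notation}

Constants, including $c$, $C$ and those implicit in $O(\cdot)$, do not depend on $p$, which is always sufficiently small. We ignore rounding where it is harmless. We use the inequalities of Harris~\cite{Harris} and of van den Berg and Kesten~\cite{BK} (the BK inequality). A subset of $\R^2$ is called infected if its lattice points are.

We represent a rational direction by a primitive vector $u\in\Z^2$, and write $\ell_u(j)=\{x\in\Z^2:\<x,u\>=j\}$ and $\HH_u(j)=\bigcup_{i<j}\ell_u(i)$. Fix an integer $\nu$ larger than $\alpha$ and than the diameter of $X\cup\{0\}$ for every $X\in\U$. A \emph{run} is a set of $\nu$ consecutive sites of a line. A site $x$ is \emph{supported} by a set $F$ if $x+X\subset F$ for some rule $X$, whether or not $x\in F$.

A set is \emph{$\kappa$-connected} if it is connected when sites at distance at most $\kappa$ are joined. By \emph{connected} we mean $\nu$-connected. Each component of $[Y]$ is the closure of its intersection with $Y$, and a union of closed sets at mutual distances greater than $\nu$ is closed.

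We use the following facts from~\cite[Lemmas 2.6, 2.8, 6.1, 2.10 and 3.5]{BDMS}; the first and last originate in~\cite{BSU}.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} $\cS$ is a finite union of closed arcs with rational endpoints. We have $\ab(u)<\infty$ at its isolated points and $\ab(u)=\infty$ at its rational interior points.
\item\label{F2} Some finite set of rational stable directions with $\ab(u)\ge\alpha$ meets every open semicircle. In particular $\diam[Y]=O(\diam Y)$ for finite $Y$.
\item\label{F3} If $\U$ is unbalanced, there is an open semicircle in which all difficulties are at most $\alpha$, and whose endpoints are rational with difficulty greater than $\alpha$.
\item\label{F4} There is a finite set $\Q_0$ of rational directions such that, for any consecutive $u,v\in\cS\cup\Q_0$, some rule $X$ satisfies $\<x,u\>\le0$ and $\<x,v\>\le0$ for all $x\in X$.
\end{enumerate}

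The next lemma is a variant of~\cite[Lemma~6.6]{BDMS}.

\begin{lemma}\label{le:dust}
Let $u$ be rational and stable, and let $N\ge1$. There is $\rho$ such that, whenever $|Z|\le N$, every site of $[Z]$ is within distance $\rho$ of $Z$, and so is every site of $[\HH_u\cup Z]\setminus\HH_u$ if this set is finite. If $\alpha(u)=\alpha$, then there are finitely many helping sets for $\HH_u$, up to translation by $\ell_u$.
\end{lemma}

\begin{proof}
Let $\rho'$ work for $N-1$. If $Z$ splits into two parts at distance more than $2\rho'+\nu$, then their closures do not interact, and we are done. Otherwise $Z$ has one of finitely many shapes, and $[Z]$ is finite. If $Z$ is far from $\HH_u$, then $[\HH_u\cup Z]=\HH_u\cup[Z]$. This leaves finitely many sets that are not contained in $\HH_u$, up to translation by $\ell_u$, and the first assertion follows. For the same reasons, a helping set can neither split nor be far from $\HH_u$.
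\end{proof}

Let $\alpha(u)=\alpha$. A \emph{type} is a class of $\alpha$-element sets under translation by $\ell_u$. A type, or one of its members, \emph{serves} $\ell_u(j)$ if its members are helping sets for $\HH_u(j)$. Each line is served by the same finite number $N_u\ge1$ of types. Fix $k$ types, and take $m+O(1)$ consecutive members of each, where $m\le p^{-\alpha-1/2}$. Then
\begin{equation}\label{eq:poisson}
\mathbb P(A\text{ contains none of these sets})=(1+o(1))e^{-km/L},
\end{equation}
uniformly in $m$. This follows from the inequalities of Harris and Janson~\cite{Jan}, since the expected number of overlapping pairs of such sets in $A$ is $O(mp^{\alpha+1})=o(1)$.

\subsubsection*{Polygons}
Let $\T$ be a finite set of rational directions meeting every open semicircle. For $a\in\R^\T$, put
\[
P(a)=\{x\in\R^2:\<x,u\>\le a_u\text{ for all }u\in\T\}.
\]
We say that $a$ is \emph{tight}, and that $P(a)$ is a \emph{$\T$-polygon}, if each line $\<x,u\>=a_u$ touches $P(a)$. Let $m_u(a)$ be the length of the $u$-side divided by $\|u\|$, and let $|a|$ be the perimeter. We use the following elementary facts.
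\begin{itemize}
\item $m_u$ is a linear function of $a$, non-decreasing in each $a_v$ with $v\ne u$. A vector $a$ is tight if and only if all these linear functions are non-negative at $a$.
\item $|a|$ is a linear function of $a$ with positive coefficients.
\item If $a$ and $a'$ are tight, then so are $a+a'$ and the coordinatewise maximum $a\vee a'$, and $P(a+a')=P(a)+P(a')$.
\end{itemize}
Let $e$ be the tight vector with $e_u=\|u\|$. If $P(a)$ and $P(a')$ are within distance $d$ of each other, then
\begin{equation}\label{eq:merge}
P(a\vee a')\text{ is contained in a translate of }P(a+a'+de),
\end{equation}
as in~\cite[Lemma~6.4]{BDMS}. Indeed, if $x\in P(a)$ is within distance $d$ of $P(a')$, then both polygons lie in $P(a+a'+de)-x$.

\subsection{The constant for balanced families}\label{se:defbal}

Let $\alpha(u)=\alpha$ and $x\ge0$. Declare each type present independently with probability $1-e^{-x}$, and let $q_u(x,k)$ be the probability that $k$ given consecutive lines are all served by present types. By Harris's inequality $q_u$ is supermultiplicative in $k$, so we may define
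\[
g_u(x)=\lim_{k\to\infty}-\frac1k\log q_u(x,k)=\inf_k-\frac1k\log q_u(x,k).
\]
These functions play the role of the traversability functions of~\cite{DH}. They are non-increasing, and $0<g_u(x)\le-\log(1-e^{-x})$ for $x>0$. The lower bound holds because distant lines are served independently.

Let $\U$ be balanced. The directions of difficulty greater than $\alpha$ lie in a minimal closed arc $I$ of length less than $\pi$, which may be a point or empty. Call the endpoints of $I$ \emph{hard}, and call $u\notin I$ \emph{soft} if $\alpha(u)=\alpha$. Let $\T$ be the set of hard and soft directions. It is finite, and it meets every open semicircle, because a semicircle that meets $I$ contains one of its endpoints.

\begin{definition}\label{de:bal}
A \emph{growth path} is a piecewise linear path $a(\cdot)$ of tight vectors in $\R^\T$ whose soft coordinates are non-decreasing and whose hard coordinates are constant. Its \emph{cost} is
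\[
\sum_{u\text{ soft}}\int g_u(m_u(a))\,da_u .
\]
Let $\lambda_R$ be the infimum of the costs of growth paths from $0$ to a vector of perimeter $R$, and let $\lambda=\sup_R\lambda_R$.
\end{definition}

Fix a vector $b\ge0$ whose hard coordinates vanish and which has $m_u(b)\ge1$ for all $u$. Such a vector is obtained by dilating and translating $P(e)$. The path $xb$, for $0\le x\le\sigma$, has cost $O\big(\int_0^\sigma-\log(1-e^{-x})\,dx\big)$. This is bounded, and it tends to $0$ as $\sigma\to0$. In particular $\lambda<\infty$. Also $\lambda\ge\lambda_1>0$, since $g_u(1)>0$.

\subsection{The constant for unbalanced families}

Let $\U$ be unbalanced, with $\cS$ finite. By~\ref{F3}, after applying an automorphism of $\Z^2$ we may assume that $(0,\pm1)$ have difficulty greater than $\alpha$. Call either of the two open semicircles between them \emph{easy} if all its difficulties are at most $\alpha$; at least one of them is easy.

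For an easy semicircle $V$, let $\T_V\neq\emptyset$ be the set of its directions of difficulty $\alpha$. For $u=(u_1,u_2)\in\T_V$ put $c_u=N_u/|u_1|$. By~\eqref{eq:poisson}, a segment of $\ell_u(j)$ of height $t\hL$ has no helping set along it with probability $p^{c_ut+o(1)}$. For $s\ge\alpha$, define
\[
t_V(s)=\min\{s-\alpha,\alpha\}\sum_{u\in\T_V}\frac1{c_u}+(s-2\alpha)_+\max_{u\in\T_V}\frac1{c_u},\qquad t(s)=\min_{V\text{ easy}}t_V(s).
\]

Let $r\ge1$ be the largest value of $|x_2|$ over all elements $x$ of rules, and let $\HH(j)$ be the union of the rows below row $j$. We say that a finite set $Z$
\begin{itemize}
\item \emph{fills} row $j$ upwards if $[\HH(j)\cup Z]$ contains that row;
\item \emph{disturbs} row $j$ upwards if $\HH(j)\cup[Z]$ supports a site in rows $j,\dots,j+r-1$.
\end{itemize}
The downward notions are defined by reflection. Filling implies disturbing, since $\HH(j)\cup[Z]$ is closed if row $j$ is not disturbed. By~\ref{F4}, a run fills its own row in both directions.

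\begin{definition}\label{de:unbal}
The \emph{$s$-price} of a finite family $\F$ of finite sets is $\sum_{Z\in\F}(|Z|-s)_+$. Let $\psi^+(s)$ be the infimum of (price)$/H$ over all $H\geq1$ and all families whose members between them fill $H$ consecutive rows, either all upwards or all downwards. Define $\psi^-(s)$ in the same way with `disturb' in place of `fill', and put
\[
\lambda^\pm=\int_\alpha^\infty\psi^\pm(s)\,dt(s).
\]
We call $\U$ \emph{regular} if $\psi^-=\psi^+$ on $[\alpha,\infty)$, and we then write $\lambda=\lambda^\pm$.
\end{definition}

The functions $\psi^-\le\psi^+\le\nu$ are non-increasing and vanish for $s\ge\nu$. A sufficient condition for regularity is that, for all $X\in\U$ and $0\le i<r$, the set $X+(0,i)$ fills row $0$ upwards and $X-(0,i)$ fills it downwards.

\section{Voracity and the growth of polygons}\label{se:growth}

For the upper bounds we use the quasi-stable directions of~\cite{BSU}. In the balanced case, let $\Q$ consist of $(\cS\cup\Q_0)\setminus I$ and the hard directions. In the unbalanced case, let $\Q=\cS\cup\Q_0$, and call no direction hard. Fix a $\Q$-polygon $B$ containing the origin, with all $m_u\ge1$, whose hard sides pass through the origin.

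To \emph{advance} a side is to move it out to the next lattice line. This changes its own length by $O(1)$ and shortens no other side. Let $\mu$ be a large constant. A site is \emph{central} for a side if its orthogonal projection lies on that side, at distance at least $\mu/4$ from the ends.

\begin{lemma}\label{le:grow}
Let $P$ be an infected $\Q$-polygon whose sides all have length at least $\mu$. Let $u\in\Q$ not be hard, and let $\ell=\ell_u(j)$ be the first line beyond $P$. Then the polygon $P'$ obtained by advancing the $u$-side becomes infected if $u$ is unstable, and also in each of the following cases.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\ell$ contains a central infected run.
\item $A$ contains a central set $Z$ with $\ell\subset[\HH_u(j)\cup Z]$, which is a translate of a set from a fixed finite list (on which $\mu$ may depend).
\item $A$ contains a central translate $Z_u+y$ with $y$ in each class of $\ell$ modulo $z_u$. Here the set $Z_u$, of size $\alpha(u)$, and the vector $z_u\in\ell_u\setminus\{0\}$ depend only on $u$.
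\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a run in $\ell$ at distance at least $\mu/8$ from the ends of the side is infected. Let $v$ be a neighbour of $u$ in $\Q$, and let $X$ be the rule given by~\ref{F4}. Let $y\in P'$ be the next site of $\ell$ towards the $v$-side. The set $y+X$ satisfies the constraints of $P'$ in directions $u$ and $v$ by the choice of $X$, and it satisfies the others because $y$ is far from all other sides. Its sites on $\ell$ lie in the run. So $y$ is infected, and we may continue to the corner, and likewise to the other corner. This proves (a).

If $u$ is unstable, then some rule lies in $\HH_u$, and a central run is infected at once. In case (b), a run next to $Z$ is infected from $\HH_u(j)\cup Z$ in bounded time. This uses only a bounded part of $\HH_u(j)$, which lies in $P$. Finally, \cite[Lemma~3.4]{BDMS} provides $Z_u$ and $z_u$ such that, under the condition in (c), all but $O(1)$ sites at each end of $P'\cap\ell$ are infected.
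\end{proof}

By (c), a side of length $m$ and difficulty at most $\alpha$ advances with probability at least $(1-e^{-cm/L})^C$. Moreover, fix $\eta>0$ and a region of diameter $p^{-O(1)}$. Let $\E$ be the event that, for each $u\in\Q$ with $0<\alpha(u)<\alpha$, every segment of length $\eta L/2$ of a line $\ell_u(j)$ in the region carries the translates required in (c). Then $\E$ is increasing, and $\mathbb P(\E)=1-o(1)$ because $Lp^{\alpha(u)}\ge1/p$.

Let $\mathcal N$ be the event that the sites of $A$ within distance $p^{-K}$ of the origin infect a lattice translate of $p^{-4\nu}B$, where $K$ is a large constant.

\begin{lemma}\label{le:end}
Suppose that $\mathbb P(\mathcal N)\ge e^{-\Psi}$, where $cL\le\Psi\le p^{-\alpha-1/2}$, and that $2\log n=(1+\eps)\Psi$. Then, with probability $1-o(1)$, we have $[A]=\Z_n^2$ on the torus and $\tau\le np^{-O(1)}$ in the plane.
\end{lemma}

\begin{proof}
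On the torus, lift $A$ periodically to $\Z^2$. With probability $1-o(1)$, every segment of $p^{-3\nu}$ sites perpendicular to a direction of $\Q$, within distance $O(n)$ of the origin, contains a run of $A$. By Lemma~\ref{le:grow}(a) and its proof, an infected polygon $x+p^{-4\nu}B$ then grows through its dilates about $x$ up to $x+CnB$, and each line takes time $O(p^{-3\nu})$.

If $C$ is large, then $x+CnB\supset[-n,n]^2$ for all $x$ in some square of side $n/2$. This square accommodates $n^2p^{O(1)}$ independent translates of $\mathcal N$, so with probability $1-o(1)$ one of them occurs. The polygon it provides is infected by time $p^{-O(1)}$.
\end{proof}

\section{The upper bound for balanced families}\label{se:upbal}

The upper bounds in part (i) of Theorems~\ref{th:main} and~\ref{th:time} follow from Lemma~\ref{le:end} and the next proposition.

\begin{prop}
If\/ $\U$ is balanced and voracious, then $\mathbb P(\mathcal N)\ge e^{-(\lambda+\eps)L}$ for every $\eps>0$ and all small $p$.
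\end{prop}

\begin{proof}
All the events below are increasing, so we may multiply their probabilities. By Lemma~\ref{le:grow}(c), for large $k$ an infected polygon $kB$ grows to $k'B$ with probability at least $\prod_{i=k}^{k'}(1-e^{-ci/L})^C$. Hence, for small $\eta$ and large $R$, we can infect $\eta LB$ with probability at least $e^{-\eps L}$, starting from a polygon of constant size contained in $A$. Similarly, $cRLB$ grows to $p^{-4\nu}B$ with probability at least $e^{-\eps L}$.

Take a growth path from $0$ to perimeter $R$ of cost at most $\lambda+\eps$. Since $\sum_um_uu=0$ and the hard directions lie in an open semicircle, the final polygon has a soft side of length $\Omega(R)$. Extend the path by moving this side a distance $\Omega(R)$ while keeping at least half of its length. This costs $O(Re^{-cR})\le\eps$, and the final polygon now contains a disc of radius $\Omega(R)$.

It remains to follow the $\Q$-polygons $L(P(a)+\eta B)$ as $a$ moves along the path. These increase, and their hard sides stay on fixed lines. After division by $L$, each has side lengths at least $m_u(a)+\eta$ for $u\in\T$, and at least $\eta$ for the other $u\in\Q$.

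Cut the path into finitely many short pieces, and in each piece advance the sides one after another to their final positions. If the pieces are short enough, no corner moves by more than $\eta L/10$ during a piece. On $\E$, the sides of difficulty less than $\alpha$ always advance.

Let $u$ be soft. Let $m^*$ be the maximum of $m_u(a)$ on the piece, and let $\Delta$ be the increase in $a_u$. Some strip parallel to $u$, containing $(m^*+\eta/2)L$ sites of each line, is central for the $u$-side throughout the piece. By voracity and Lemma~\ref{le:grow}(b), it suffices that each of the $\Delta L+O(1)$ lines to be crossed is served by a subset of $A$ in this strip. Put $x=m^*+\eta/2$. By~\eqref{eq:poisson} and inclusion--exclusion, a block of $k$ lines is served with probability $q_u(x,k)+o(1)$. Taking $k$ large, all the lines are served with probability at least $\exp(-(g_u(x)+\eps')\Delta L-O(1))$, where $\eps'$ is as small as we wish.

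Now $g_u(x)\le g_u(m_u(a))$ throughout the piece. So the product of these bounds is at least $e^{-(\lambda+3\eps)L}$, and $\mathbb P(\mathcal N)\ge e^{-(\lambda+6\eps)L}$.
\end{proof}

\section{The upper bound for unbalanced families}\label{se:upunbal}

In this section $\U$ is unbalanced and voracious, and $\cS$ is finite. We begin with horizontal growth.

\begin{lemma}\label{le:horizup}
Let $s>\alpha$, $t>t(s)$ and $h=t\hL$. There is an increasing event of probability at least $e^{-L}$ on which a given infected $Ch\times h$ rectangle infects a $p^{-s}\times h$ rectangle occupying the same rows.
\end{lemma}

\begin{proof}
Let $V$ be an easy semicircle with $t_V(s)=t(s)$, and let $\eta$ be small. The rectangle contains a translate of a dilate of $B$ of height $h$. Repeatedly advance any side whose direction is in $V$, whose height is at least $\eta\hL$, and to which Lemma~\ref{le:grow} applies. All sides keep length at least $\mu$, and the sides with directions in $V$ always have total width $O(h)$. It therefore suffices to ensure that we do not get stuck before moving a distance $2p^{-s}$.

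Divide the rows into intervals of height $\eta\hL/10$. A \emph{facet} is a segment of a line $\ell_u(j)$, with $u\in\T_V$, whose rows form a union of these intervals. It is \emph{empty} if no subset of $A$ in those rows serves $\ell_u(j)$. A facet of height $t_u\hL$ is empty with probability $p^{c_ut_u+o(1)}$.

Suppose that $\E$ holds and that we are stuck. Then every side of height at least $\eta\hL$ with direction in $V$ has its direction in $\T_V$. By voracity, the next line contains an empty facet covering all but $\eta\hL$ of its height. So in some window of width $O(h)$ there are empty facets, in distinct directions and in disjoint sets of rows, whose heights $t_u\hL$ satisfy
\[
\sum_ut_u\ge t-O(\eta)>t_V(s)+\eta.
\]

If $s\le2\alpha$, it follows that $c_ut_u>s-\alpha+c\eta$ for some $u$. There are $O(p^{-s})$ facets with this property. By Harris's inequality, none is empty with probability at least $\exp(-p^{-\alpha+c\eta+o(1)})$.

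If $s>2\alpha$, it follows instead that
\[
\sum_u(c_ut_u-\alpha)_+\ge\Big(\min_{u\in\T_V}c_u\Big)\Big(\sum_ut_u-\sum_{u\in\T_V}\frac\alpha{c_u}\Big)>s-2\alpha+c\eta.
\]
There are $O(1)$ choices for the rows of the facets, and facets in disjoint rows are independent. So a given window contains such a configuration with probability at most
\[
O(1)\cdot\max\prod_u\min\big\{1,\,O(h)\,p^{c_ut_u+o(1)}\big\}\le p^{s-2\alpha+c\eta+o(1)}.
\]
We need only consider $O(p^{\alpha-s})$ windows, and Harris's inequality gives the same bound as before.
\end{proof}

\begin{prop}
For every $\eps>0$ and all small $p$, we have
\[
\mathbb P(\mathcal N)\ge\exp\big(-(\lambda^++\eps)\hL\log(1/p)\big).
\]
\end{prop}

\begin{proof}
Let $\alpha=s_0<s_1<\dots<s_m=6\nu$ be a fine partition, and put $h_i=(t(s_i)+\eps)\hL$. By Lemma~\ref{le:grow}(a), applied to dilates of $B$, a $Ch_1\times h_1$ rectangle can be infected using $O(h_1)$ prescribed sites. These belong to $A$ with probability $p^{O(h_1)}$.

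Suppose that a $Ch_i\times h_i$ rectangle is infected. Use Lemma~\ref{le:horizup} to obtain a $p^{-s_i}\times h_i$ rectangle. It contains a $\Q$-polygon of height $h_i$ whose sides are all long and whose horizontal sides have length at least $p^{-s_i}/2$.

For $i<m$, choose a family $\F$ that fills $H$ consecutive rows, say upwards, with $s_i$-price at most $(\psi^+(s_i)+\eps)H$. Divide the next $h_{i+1}-h_i$ rows into blocks of $H$ rows. For each block and each $Z\in\F$, ask that $A$ contain a translate of $Z$ at the appropriate height, above the middle half of the top side. Each request is met with probability $\Omega(p^{(|Z|-s_i)_+})$. So all of them are met with probability at least
\[
p^{(\psi^+(s_i)+2\eps)(h_{i+1}-h_i)}.
\]
The ends of the top side move by only $O(\hL)=o(p^{-s_i})$. Hence Lemma~\ref{le:grow}(b) advances it through all of these rows, and we obtain a $Ch_{i+1}\times h_{i+1}$ rectangle.

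For $i=m$, with probability $1-o(1)$ each of the next $Cp^{-4\nu}$ rows contains a run above the middle half of the top side, and then $\mathcal N$ occurs. Finally, $\sum_i\psi^+(s_i)(t(s_{i+1})-t(s_i))$ tends to $\lambda^+$ as the partition is refined, since $\psi^+$ is monotone. The result follows from Harris's inequality, as $\eps$ was arbitrary.
\end{proof}

With Lemma~\ref{le:end}, this gives the upper bounds in part (ii) of both theorems. By~\eqref{eq:BDMS}, it also shows that $\lambda^+>0$.

\section{Spanning sets and barriers}\label{se:span}

From now on we do not assume voracity. Call a finite set $Y$ \emph{spanning} if $[Y]$ is connected.

We recall the spanning algorithm of~\cite{BDMS}. Start from the singletons of a spanning set $Y$, and repeatedly unite two parts whose closures are within distance $\nu$. Every part produced is spanning, and the process ends with $Y$. We call the resulting binary tree of subsets a \emph{merge tree} of $Y$. By~\ref{F2}, it shows that if $C\le k\le\diam[Y]$, then $Y$ has a spanning subset whose closure has diameter between $k$ and $Ck$.

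The next lemma is proved with the covering algorithm of~\cite{BSU,BDMS}. Covering was used to bound spanning probabilities in a similar way in~\cite{HM}.

\begin{lemma}\label{le:extremal}
There is $\kappa$ such that every spanning set $Y$ with $k=\diam[Y]$ sufficiently large contains $\Omega(k)$ disjoint $\kappa$-connected sets of size $\alpha$.
\end{lemma}

\begin{proof}
Use polygons whose directions are given by~\ref{F2}. Let $\rho$ be given by Lemma~\ref{le:dust} for these directions and $N=\alpha$, and put $\kappa=2\rho+\nu$. If $D$ is a polygon and $|Z|<\alpha$, then every site of $[D\cup Z]\setminus D$ is within distance $\rho$ of $Z$, since it lies outside one of the half-planes defining $D$.

Take a maximal family of disjoint $\kappa$-connected subsets of $Y$ of size $\alpha$, and suppose that it has $m$ members. Cover each member by a minimal polygon. Repeatedly replace two polygons within distance $(\alpha+2)\kappa$ by the smallest polygon containing both. By~\eqref{eq:merge}, the final polygons have total perimeter $O(m)$.

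Each $\kappa$-component $Z$ of the rest of $Y$ has fewer than $\alpha$ sites. So it is within distance $\kappa$ of at most one final polygon $D(Z)$; put $D(Z)=\emptyset$ if there is none. The $\rho$-neighbourhood of $Z$ is at distance more than $\nu$ from every other final polygon, and from the $\rho$-neighbourhood of every other such component. Hence the union of the polygons and the sets $[D(Z)\cup Z]$ is closed, and its components have diameter $O(m+1)$. It contains $[Y]$, so $k=O(m+1)$.
\end{proof}

Call a component \emph{large} if its diameter is at least $k_0$, a sufficiently large constant depending only on $\U$.

\begin{lemma}\label{le:large}
Let $|S|\le p^{-3\nu}$. With probability $1-o(1)$, the set $[A\cap S]$ has no large component. Moreover, for every $\Lambda\ge1$ there is $\delta_0>0$ such that, for $1\le k\le\delta_0L$, the large components of $[A\cap S]$ have total diameter at least $k$ with probability at most $e^{-\Lambda k}$.
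\end{lemma}

\begin{proof}
Let $E(x,i)$ be the event that $A$ contains a spanning set $Y\ni x$ with $\lfloor\diam[Y]\rfloor=i$. By Lemma~\ref{le:extremal}, for $i\ge k_0$ we have
\[
\mathbb P(E(x,i))\le\binom{O(i^2)}{ci}p^{\alpha ci}\le(Ci/L)^{ci}.
\]
If $k_0$ is large and $\delta_0$ is small, it follows that
\[
\Sigma:=\sum_{x\in S}\ \sum_{k_0\le i\le C\delta_0L}e^{2\Lambda(i+1)}\,\mathbb P(E(x,i))=o(1).
\]
Indeed, each term is at most $p^{ci/3}$ when $i\le p^{-1/2}$, and at most $e^{-i}$ otherwise.

If some component has diameter greater than $\delta_0L$, we can pass to a spanning subset whose closure has diameter between $\delta_0L$ and $C\delta_0L$. The first assertion follows. Also, if the total diameter is at least $k$, then some of the events counted in $\Sigma$ occur disjointly, with $\sum(i+1)\ge k$. By the BK inequality this has probability at most $e^{-2\Lambda k}e^\Sigma\le e^{-\Lambda k}$.
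\end{proof}

In particular, if $|S|\le p^{-3\nu}$ then
\begin{equation}\label{eq:origin}
\mathbb P(0\in[A\cap S])=o(1),
\end{equation}
since without a large component this event requires a site of $A$ within distance $k_0$ of the origin.

The following deterministic lemma describes when an infected region is unable to grow. Let $\T_0$ be a finite set of rational stable directions, each satisfying either $\alpha(u)=\alpha$ or $\ab(u)>\alpha$. Directions of the second kind have no helping sets. Let $M$ be a large constant, depending on $\T_0$ and $k_0$.

\begin{lemma}\label{le:barrier}
Let $P=\bigcap_{u\in\T_0}\HH_u(j_u)$, let $U$ be the set of sites outside $P$ within distance $M$ of $P$, and let $Y$ be finite. Suppose that
\begin{enumerate}[label=\textup{(\alph*)}]
\item no subset of $Y\cap U$ serves any of the lines $\ell_u(j_u)$;
\item $Y\cap U$ does not contain $\alpha+1$ sites forming a set of diameter at most $M$;
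\item no large component of $[Y]$ meets $U$.
\end{enumerate}
Then every component of $[P\cup Y]$ that meets $P$ is contained in $P\cup U$.
\end{lemma}

\begin{proof}
We may assume that $Y\cap P=\emptyset$. Let $d(\cdot)$ denote distance from $P$. Take $\rho$ from Lemma~\ref{le:dust} for $\T_0$ and $N=\alpha$, and put $\kappa=2\rho+\nu$. Call a $\kappa$-component $Z$ of $Y$ \emph{near} if it has a site with $d\le M/2$.

By (b), a near component has at most $\alpha$ sites and lies in $U$. By (a) and Lemma~\ref{le:dust}, the set $[P\cup Z]\setminus P$ lies within distance $\rho$ of $Z$. Hence
\[
F=P\cup\bigcup_{Z\text{ near}}[P\cup Z]
\]
is closed, and the components of $F\setminus P$ have diameter at most $d_0:=(\alpha+2)\kappa$.

Every site of $F$ with $d>d_0$ belongs to $[Y]$, since it comes from a set $Z$ that is too far from $P$ to interact with it. Conversely, by (c), a site of $[Y]\setminus P$ with $d\le M/4$ lies in a component of diameter less than $k_0$. It is therefore infected by sites of near components, and so belongs to $F$.

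Since $M/4>d_0+2\nu$, each translate of a rule lies either in $\{d\le M/4\}$ or in $\{d>d_0\}$. Thus $F\cup[Y]$ is closed, and it agrees with $F$ on $\{d\le M/4\}$. No component of $F\setminus P$ is big enough to reach from $\{d\le\nu\}$ to $\{d\ge M/4-\nu\}$, and the lemma follows.
\end{proof}

\begin{remark}\label{re:torus}
We prove the lower bounds on $p_c$ and $\tau$ together. Let $2\log n=(1-\eps)\Phi$. We shall show that, with probability $1-o(1)$, the origin is not infected at all on $\Z_n^2$, and is not infected by time $n$ on $\Z^2$. In the first case we lift $A$ periodically to $\Z^2$, and in the second we discard the sites at distance more than $\nu n$ from the origin. Each event that we estimate concerns a region of diameter $p^{-O(1)}<n$, on which the sites are independent. In both cases there are $O(n^2)$ positions for such a region.
\end{remark}

\section{The lower bound for balanced families}\label{se:lowbal}

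Let $\U$ be any balanced family, and fix $\eps>0$. We choose constants in the following order: a large $R$ with $\lambda_R\ge\lambda-\eps$; a small $\eta$; a set $\T'$ of directions; a large $\Lambda$ and a small $\gamma$; and finally a small $\delta$.

\subsection{A stable form of the variational problem}

A hard direction with $\ab(u)\le\alpha$ is an endpoint of a non-trivial arc of $\cS$. Form $\T'$ from $\T$ by replacing each such direction with a very close rational direction in the interior of that arc. By~\ref{F1}, every hard direction of $\T'$ satisfies $\ab(u)>\alpha$.

Define the \emph{relaxed cost} of a growth path of $\T'$-polygons by replacing $g_u(m_u)$ with $g_u(m_u+\eta)$ in Definition~\ref{de:bal}. For tight $a\in\R^{\T'}$, let $W_\sigma(a)$ be the infimum of the relaxed costs of growth paths that start at some vector of perimeter at most $\sigma$ and end at some vector $a'\ge a$. This is monotone in $a$, invariant under translations of the polygon, and zero when $|a|\le\sigma$.

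If $a(\cdot)$ is a growth path and $a^*$ is tight, then $a(\cdot)+a^*$ and $a(\cdot)\vee a^*$ are growth paths, and their costs, relaxed or not, are no larger. For the sum this holds because $m_u$ is linear. For the maximum, the coordinate $u$ moves only when $a_u\ge a^*_u$, and then $m_u(a\vee a^*)\ge m_u(a)$. Concatenating such paths, we obtain
\begin{equation}\label{eq:Wsum}
W_{\sigma+\sigma'}(a+a')\le W_\sigma(a)+W_{\sigma'}(a'),
\end{equation}
and also
\begin{equation}\label{eq:Wpath}
W_\sigma(a')\le W_\sigma(a)+w
\end{equation}
whenever a growth path of relaxed cost $w$ leads from $a$ to $a'$.

\begin{lemma}\label{le:stable}
If $|a|\ge R$, then $W_\eta(a)\ge\lambda-2\eps$.
\end{lemma}

\begin{proof}
Consider a growth path $a(\cdot)$ of $\T'$-polygons that starts at perimeter at most $\eta$, stopped when the perimeter reaches $R$. Translate it so that the first polygon contains the origin. Rescale each new normal vector to have the length of the one it replaces, and identify $\R^{\T'}$ with $\R^\T$.

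The path stays in a bounded set depending only on $R$ and $\T$. On this set the side length functions $m'_u$ of $\T'$ differ from those of $\T$ by at most $\eta$, provided that $\T'$ is close enough to $\T$. Hence $\tilde a=a+2\eta b$ satisfies $m_u(\tilde a)\ge m_u'(a)+\eta$ for every $u$. So $\tilde a(\cdot)$ is a growth path of $\T$-polygons that reaches perimeter $R$, and its cost is at most the relaxed cost of $a(\cdot)$.

After a translation, the path $\tilde a(\cdot)$ starts below $C\eta b$, where $C$ depends only on $\T$. Follow $xb$ for $0\le x\le C\eta$, at cost at most $\eps$, and then follow $\tilde a(\cdot)\vee C\eta b$. The total cost is at least $\lambda_R\geq\lambda-\eps$.
\end{proof}

\subsection{One step of growth}

In the rest of this section, polygons are $\T'$-polygons, and implicit constants may depend on $R$, $\eta$ and $\T'$. A \emph{step} is a pair $a\le a'$ of tight vectors such that $La$ and $La'$ have integer entries, $|a'|\le3R$, and $\delta\le|a'|-|a|\le3\delta$. Note that $a'_u-a_u=O(\delta)$ for every $u$. Put
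\[
w(a,a')=\sum_{u\text{ soft}}g_u\big(m_u(a)+\eta/2\big)(a'_u-a_u).
\]
Write $D=P(La)$ and $D'=P(La')$. A set $Y\subset D'\setminus D$ \emph{realizes} the step if some component of $[D\cup Y]$ meets $D$ and every side of $D'$.

\begin{lemma}\label{le:step}
For each step there are increasing events $\mathcal G$ and $\mathcal B$ such that every set that realizes the step belongs to $\mathcal G\cup\mathcal B$, and
\[
\mathbb P(\mathcal B)\le e^{-\Lambda\delta L},\qquad\mathbb P(\mathcal G)\le e^{-(w(a,a')-\gamma\delta)L}.
\]
Moreover, $\mathcal G$ is empty if $a'_u-a_u>\gamma\delta$ for some hard $u$.
\end{lemma}

\begin{proof}
Choose a large integer $k$ and then a small $\gamma'$, both depending on $\gamma$ but not on $\delta$. Let $S_u=\{x\in D':\<x,u\>>La_u\}$. It consists of $n_u=(a'_u-a_u)L$ lines, each with at most $(m_u(a)+O(\delta))L$ sites. Let $\Gamma$ be the union of the pairwise intersections of the sets $S_u$, so that $|\Gamma|=O(\delta^2L^2)$.

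Suppose that $Y$ realizes the step. For each line $\ell_u(j)$ of $S_u$, other than the last $O(1)$, one of the conditions of Lemma~\ref{le:barrier} must fail for $P=\HH_u(j)$ and the set $Y\cap S_u$. Call a line of $S_u$ \emph{spoiled} if (b) or (c) fails, or if it is served by a subset of $Y\cap S_u$ that meets $\Gamma$.

Let $\mathcal B$ be the event that, for some $u$, at least $\gamma'\delta L$ lines are spoiled. Let $\mathcal G$ be the event that, for every $u$, all but $2\gamma'\delta L$ lines of $S_u$ are served by subsets of $Y\cap S_u\setminus\Gamma$. Then $Y\in\mathcal G\cup\mathcal B$. The last assertion of the lemma holds because hard directions have no helping sets.

On $\mathcal B$, one of the three causes spoils at least $\gamma'\delta L/3$ lines of some $S_u$. We treat them in turn.
\begin{itemize}
\item Condition (b) fails for a given line with probability $O(Lp^{\alpha+1})=O(p)$, independently for distant lines. This case has probability at most $2^{n_u}O(p)^{c\gamma'\delta L}$.
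\item If (c) is the cause, then the large components of $[A\cap S_u]$ have total diameter at least $c\gamma'\delta L$, and Lemma~\ref{le:large} applies.
\item In the remaining case, $A$ contains $c\gamma'\delta L$ disjoint helping sets that meet $\Gamma$. This has probability at most
\[
\binom{O(\delta^2L^2)}{c\gamma'\delta L}p^{\alpha c\gamma'\delta L}\le(C\delta/\gamma')^{c\gamma'\delta L}.
\]
\end{itemize}
For small $\delta$, each probability is at most $e^{-2\Lambda\delta L}$. This proves the bound for $\mathcal B$.

The sets $S_u\setminus\Gamma$ are disjoint, so in bounding $\mathbb P(\mathcal G)$ we may treat the soft directions separately. Choose $n_u/(k+C)-1$ blocks of $k$ consecutive lines of $S_u$, separated by gaps of $C$ lines so that they are served independently. Put $x=m_u(a)+\eta/2$. By~\eqref{eq:poisson}, a block is entirely served with probability at most $q_u(x,k)+o(1)\le e^{-kg_u(x)+o(1)}$, uniformly in $x$.

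On $\mathcal G$, all but $2\gamma'\delta L$ blocks are entirely served. We take a union bound over the exceptional blocks, and use $n_u=O(\delta L)$ and $g_u(x)\le g_u(\eta/2)$. The resulting probability is at most
\[
\exp\Big(-g_u(x)n_u+O\big(k^{-1}+k\gamma'+\gamma'\log(1/\gamma')\big)\delta L\Big).
\]
Multiplying over the soft directions gives the bound for $\mathcal G$.
\end{proof}

We need two properties of a step for which $\mathcal G$ is non-empty. First, some soft coordinate increases by $\Omega(\delta)$. Hence
\begin{equation}\label{eq:c0}
w(a,a')\ge c_0\delta
\end{equation}
for some $c_0>0$ that does not depend on $\gamma$ or $\delta$. Second,
\begin{equation}\label{eq:Wstep}
W_{\sigma+O(\gamma\delta)}(a')\le W_\sigma(a)+w(a,a').
\end{equation}
To see this, let $a''$ have the soft coordinates of $a'$ and the hard coordinates of $a$. If $C$ is large, then $a''+C\gamma\delta e$ is tight and at least $a'$. The straight path to it from $a+C\gamma\delta e$ is a growth path. Along this path $m_u\ge m_u(a)-O(\delta)$, so its relaxed cost is at most $w(a,a')$. Now apply~\eqref{eq:Wsum} and~\eqref{eq:Wpath}.

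\subsection{Hierarchies}

For a finite set $Y$, let $a(Y)$ be the tight vector such that $P(La(Y))$ is the smallest polygon containing $Y$. This polygon contains $[Y]$, since its directions are stable.

\begin{prop}\label{pr:lowbal}
The probability that $A$ contains a spanning set $Y$ that includes a given site and satisfies $R\le|a(Y)|\le3R$ is at most $e^{-(\lambda-3\eps)L}$.
\end{prop}

\begin{proof}
Take a merge tree of $Y$, and keep only the nodes $Y'$ with $|a(Y')|\ge\delta$. Call the leaves of the remaining tree \emph{seeds}. By~\eqref{eq:merge}, a seed has perimeter at most $3\delta$, and a node with only one remaining child exceeds that child's perimeter by at most $2\delta$.

From each seed, and from each node with two remaining children, follow the chain of ancestors that have only one remaining child. Cut this chain into steps, leaving a final piece along which the perimeter increases by less than $\delta$. A step from $Y'$ to $Y''$ is realized by the sites of $Y''$ outside the polygon of $Y'$. Call the step \emph{bad} if this set belongs to $\mathcal B$, and \emph{good} otherwise. The sets realizing the steps, together with the seeds, are pairwise disjoint.

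By Lemma~\ref{le:large}, a given polygon is the polygon of a seed with probability at most $e^{-\Lambda\delta L}$. Let $N=\lceil(\lambda+1)/(\Lambda\delta)\rceil$. There are $p^{-O(1)}$ possible polygons. So, by the BK inequality, the probability that there are $N$ or more seeds and bad steps in total is at most $p^{-O(N)}e^{-N\Lambda\delta L}\le e^{-\lambda L}$.

Otherwise there are fewer than $2N$ chains, and each has at most $3R/\delta$ steps. Record the tree of chains, the polygons at the ends of all the pieces, and which steps are good. There are $p^{-O(1)}$ possible records, where the exponent now depends on $\delta$. Fix a record, and suppose that it has $G$ good steps, whose values $w(a,a')$ sum to $w$. By~\eqref{eq:c0} we have $G\delta\le w/c_0$. So, by Lemma~\ref{le:step} and the BK inequality, the record occurs with probability at most
\[
e^{-(1-\gamma/c_0)wL}.
\]

It remains to show that $w\ge\lambda-2\eps$, and we may suppose that $w\le\lambda$. We bound $W$ by working up the tree from the seeds, where $W_{3\delta}=0$.
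\begin{itemize}
\item At a good step we use~\eqref{eq:Wstep}.
\item At a bad step or a final piece we have $a'\le a+O(\delta)e$, so $W_{\sigma+O(\delta)}(a')\le W_\sigma(a)$ by~\eqref{eq:Wsum}.
\item At a node with two children we use~\eqref{eq:merge} and~\eqref{eq:Wsum}.
\end{itemize}
We obtain $W_\sigma(a(Y))\le w$, where
\[
\sigma=O(N\delta+G\gamma\delta)=O(1/\Lambda+\delta+\gamma/c_0)\le\eta.
\]
Lemma~\ref{le:stable} now gives $w\ge\lambda-2\eps$, as required.
\end{proof}

\begin{proof}[Proof of the lower bounds in part \textup{(i)}]
Work as in Remark~\ref{re:torus}. If the origin is infected, then $0\in[Y]$ for some spanning set $Y\subset A$. If $|a(Y)|<R$, then $Y$ lies within distance $O(L)$ of the origin, and this has probability $o(1)$ by~\eqref{eq:origin}. Otherwise, by~\eqref{eq:merge}, some node of a merge tree of $Y$ has perimeter between $R$ and $3R$. By Proposition~\ref{pr:lowbal} this has probability $O(n^2)e^{-(\lambda-3\eps)L}$. The result follows, since $\eps$ is arbitrary.
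\end{proof}

\section{The lower bound for unbalanced families}\label{se:lowunbal}

Let $\U$ be unbalanced, with $\cS$ finite. We prove the lower bounds in part (ii) with the constant $\lambda^-$, which we may assume is positive. As in~\cite{DvE,BDMS}, we obtain independence by allowing each crossing to have help from both sides.

\subsection{Horizontal crossings}

Let $S$ be a rectangle. Infect $A\cap S$, together with all sites outside $S$ in the rows of $S$. We say that $S$ is \emph{crossed horizontally} if a component of the closure meets both the part to the left of $S$ and the part to its right. Note that this closure stays in the rows of $S$.

\begin{lemma}\label{le:horiz}
Let $\alpha<s\le\nu$ and $0<t<t(s)$. There is $\zeta>0$ such that a rectangle of width $p^{-s}/2$ and height $t\hL$ is crossed horizontally with probability at most $\exp(-p^{-\alpha-\zeta})$.
\end{lemma}

\begin{proof}
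For each of the two semicircles $V$ we choose numbers $t_u>0$, for $u\in\T_V$, with $\sum t_u>t$. If $V$ is not easy, let $\T_V$ consist of one of its directions of difficulty greater than $\alpha$, and put $c_u=0$ and $t_u=2t$. If $V$ is easy, then $t<t_V(s)$. So we can arrange that $c_ut_u<s-\alpha$ for all $u$, and that $c_ut_u<\alpha$ for all but at most one $u\in\T_V$. Fix $\gamma$ with $\max_uc_ut_u<\gamma<s-\alpha$. If $s>2\alpha$, we also require that $\gamma>\alpha$.

For each $V$, take a convex region bounded by one line in each direction of $\T_V$, whose $u$-side has height $(t_ut/\sum t_v)\hL$ within the rows of the rectangle. One of these regions extends infinitely to the left, and the other to the right. The boundary of either fits in a \emph{window}, by which we mean a set of $C\hL$ consecutive columns.

Place the boundary in a window, and allow each side to be moved to any of $L$ consecutive lines, which we call its \emph{band}. Since $L=o(\hL)$, the $u$-side and its $O(M)$-neighbourhood stay within a fixed interval of $t_u\hL$ rows, if we ignore the rows outside the rectangle.

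Call a line of the band \emph{clear} if, in those rows, no subset of $A$ serves it, and no set of $\alpha+1$ sites of $A$ with diameter at most $M$ lies within distance $CM$ of it. By~\eqref{eq:poisson} and Harris's inequality, a line is clear with probability at least $p^{c_ut_u+o(1)}$. Distant lines are clear independently.

Divide the rectangle into blocks of consecutive columns, and let $Y$ be the set of sites of $A$ in a given block. Call the block \emph{sealed} if the left region can be placed in its left third, and the right region in its right third, with every side on a clear line that is not within distance $CM$ of a large component of $[Y]$. Blocks are sealed independently.

We claim that a sealed block prevents a crossing. Let $P_1$ and $P_2$ be the two regions, intersected with the rows of the rectangle. Let $F_i$ be the union of the components of $[P_i\cup Y]$ that meet $P_i$. By Lemma~\ref{le:barrier}, $F_i$ stays within distance $O(M)$ of $P_i$. The set $F_3=[Y\setminus(F_1\cup F_2)]$ lies in the union of the other components of $[P_i\cup Y]$, for each $i$. Thus $F_1$, $F_2$ and $F_3$ are closed and at mutual distances greater than $\nu$. Their union contains every initially infected site, which proves the claim.

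Suppose first that $s\le2\alpha$, so that $\gamma<\alpha$, and let each block consist of three windows. By Chernoff's inequality, every band has at least $Lp^\gamma$ clear lines, except with probability $O(e^{-Lp^\gamma})$. By Lemma~\ref{le:large}, with the same exceptional probability, fewer than $Lp^\gamma$ lines of each band pass near a large component. There are $\Omega(p^{-s}/\hL)$ blocks, so none is sealed with probability at most $\exp(-p^{\gamma-s+o(1)})$.

Now suppose that $s>2\alpha$, and take blocks of width $p^{-\gamma}$. A band with $c_ut_u<\alpha$ has a clear line with probability $1-o(1)$. Any other band has one with probability at least $p^{c_ut_u-\alpha+o(1)}$, and each region has at most one such band. Each third of the block contains $p^{\alpha-\gamma+o(1)}$ disjoint windows. By Harris's inequality and the choice of $\gamma$, with probability $1-o(1)$ each region has a window in which all its bands have clear lines. By Lemma~\ref{le:large}, with probability $1-o(1)$ the block has no large component. So again no block is sealed with probability at most $\exp(-p^{\gamma-s+o(1)})$. Since $s-\gamma>\alpha$, the lemma follows.
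\end{proof}

\subsection{Vertical crossings}

Let $S$ be a rectangle with rows $0,\dots,H-1$. Infect $A\cap S$, together with all other rows of $\Z^2$. We say that $S$ is \emph{crossed vertically} if every $r$ consecutive rows among $0,\dots,H-1$ contain a site supported by the closure.

\begin{lemma}\label{le:vert}
Let $\alpha\le s\le\nu$ and $\eps>0$, and let $H$ be a sufficiently large constant. A rectangle $S$ with $H$ rows and width $O(p^{-s})$ is crossed vertically with probability at most $p^{(\psi^-(s)-\eps)H}$.
\end{lemma}

\begin{proof}
Write $\psi=\psi^-(s)$ and $Y=A\cap S$, and suppose that $S$ is crossed. We first show that
\begin{equation}\label{eq:updown}
\begin{gathered}
\text{if $0\le j<H$ and $Y$ does not disturb row $j$ upwards,}\\
\text{then it disturbs row $j'$ downwards whenever $j+2r<j'<H$.}
\end{gathered}
\end{equation}
Otherwise, consider the union of $[Y]$, the rows below $j$, and the rows above $j'$. No translate of a rule meets both half-planes. So this union is closed and supports no site in rows $j,\dots,j+r-1$. This contradicts the crossing.

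Put $N=\nu(H+1)$, take $\rho$ for this $N$ from Lemma~\ref{le:dust}, and call the $(2\rho+\nu)$-components of $Y$ \emph{clusters}. Some cluster has $N$ or more sites with probability $O(p^{N-s})=O(p^{\nu H})$, so suppose that none does. Then the closures of the clusters are more than $\nu$ apart, so each row disturbed by $Y$ is disturbed by a single cluster. Choose a family $\F$ of at most $2H$ clusters that disturbs, in each direction, all the rows of $S$ that $Y$ does. Let $\Pi$ be its $s$-price.

We claim that $\Pi\ge\psi H-O(\sqrt H)$. We may assume that $\Pi\le\nu H$, so that the members of $\F$ have at most $3\nu H$ sites in total. Let $J$ be the set of rows of $S$ that are not disturbed upwards. Any one row can be disturbed by adding a run, at a price of at most $\nu$. So if $|J|<\sqrt H$, the claim follows from the definition of $\psi$.

Otherwise, among the lowest $\lceil\sqrt H\rceil$ elements of $J$, choose $j$ so that rows $j,\dots,j+r-1$ contain $O(\sqrt H)$ sites of the members of $\F$. For $Z\in\F$, let $Z^-$ be its part below row $j+r$, and let $Z^+$ be its part in row $j$ and above. No site in rows $j,\dots,j+r-1$ is supported by $[Z]$. Hence $[Z]$ agrees with $[Z^-]$ below row $j+r$, and with $[Z^+]$ from row $j$ upwards.

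It follows that the sets $Z^-$ disturb upwards all but $O(\sqrt H)$ of the rows $0,\dots,j-1$. By~\eqref{eq:updown}, the sets $Z^+$ disturb downwards all but $O(1)$ of the rows $j,\dots,H-1$. Their combined price is therefore at least $\psi j+\psi(H-j)-O(\sqrt H)$. On the other hand,
\[
(|Z^-|-s)_++(|Z^+|-s)_+\le(|Z|-s)_++|Z^-\cap Z^+|.
\]
Summing over $Z\in\F$ proves the claim.

There are boundedly many possibilities for $\F$, up to horizontal translation of each member. A horizontal translate of a given set $Z$ appears in $A\cap S$ with probability $O(p^{(|Z|-s)_+})$. By the BK inequality, each possibility occurs with probability $O(p^\Pi)$, and the lemma follows.
\end{proof}

\subsection{The chain of ancestors}

\begin{proof}[Proof of the lower bounds in part \textup{(ii)}]
Work as in Remark~\ref{re:torus}, and suppose that $0\in[A]\setminus A$. For each $x\in[A]\setminus A$, choose a rule $X$ such that $x+X$ is infected before $x$, and call the sites of $(x+X)\setminus A$ the \emph{parents} of $x$. Let $\anc(x)$ consist of $x$ and all its ancestors, and let $h(x)$ and $w(x)$ be its height and width.

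The set $\anc(x)$ is connected, and it meets every $r$ consecutive rows within its vertical range. Each of its sites is supported by the closure of the sites of $A$ within distance $\nu$ of $\anc(x)$. Also, $w(x)$ is at most $2\nu$ plus twice the largest width of a parent, and likewise for $h(x)$.

Fix $\eps>0$, let $\alpha=s_0<s_1<\dots<s_m=\nu$ be a fine partition, and put $h_i=(1-\eps)t(s_i)\hL$. Suppose that some $x\in\anc(0)$ and $i\geq1$ satisfy $h(x)\le h_i$ and $w(x)\ge p^{-s_i}$. Then a rectangle of width $p^{-s_i}/2$ and height $h_i+2\nu$ is crossed horizontally. By Lemma~\ref{le:horiz}, this has probability $O(n^2)\exp(-p^{-\alpha-\zeta})=o(1)$. So we may assume that
\begin{equation}\label{eq:narrow}
h(x)\le h_i\quad\Longrightarrow\quad w(x)<p^{-s_i}
\end{equation}
for all $x\in\anc(0)$ and $1\le i\le m$. By~\eqref{eq:narrow} and~\eqref{eq:origin}, we may also assume that $h(0)>h_m$.

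Put $x_{m+1}=0$. For $i=m,\dots,1$ in turn, let $x_i$ be a site of $\anc(x_{i+1})$ with $h(x_i)>h_i$ that is infected as early as possible. Its parents have height at most $h_i$. So $h(x_i)\le3h_i$ and, by~\eqref{eq:narrow}, $w(x_i)\le3p^{-s_i}$. The bounding boxes $R_1\subset\dots\subset R_m$ of the sets $\anc(x_i)$ can therefore be chosen in $n^2p^{-O(1)}$ ways. Fix one such choice.

Divide the rows into slices of $H$ consecutive rows, with $H$ large. If a slice lies within the rows of $R_i$, then its part within distance $\nu$ of the columns of $R_i$ is crossed vertically. For $i=1,\dots,m$ in turn, choose $(h_i-h_{i-1})/H-O(1)$ such slices that have not been chosen before. The corresponding crossings are independent. By Lemma~\ref{le:vert}, the probability that all of them occur is at most $p^\Xi$, where
\[
\Xi=\sum_{i=1}^m\big(\psi^-(s_i)-\eps\big)(h_i-h_{i-1})-O(1)\ge\big(\lambda^--O(\eps)\big)\hL
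\]
if the partition is fine enough. Thus the origin is infected with probability at most
\[
o(1)+n^2\exp\Big(-\big(\lambda^--O(\eps)\big)\hL\log(1/p)\Big).
\]
Since $\eps$ is arbitrary, this gives the required bound.
\end{proof}

This completes the proofs of Theorems~\ref{th:main} and~\ref{th:time}. To pass from $2\log n=(1+o(1))\Phi$ to the formula in Theorem~\ref{th:main}(ii), note that $\log(1/p)\sim\alpha^{-1}\log\log n$ at the threshold.

\section{Examples and open problems}

We begin with a balanced family that has infinitely many stable directions. Let
\[
\U=\big\{\{(-1,0),(-1,1)\},\ \{(0,-1),(1,-1)\}\big\}.
\]
Its stable set consists of $u=(1,1)$ and the closed arc from $(-1,0)$ to $(0,-1)$. The helping sets for $\HH_u$ are the single sites of $\ell_u$, and each of them infects the whole line. So $\U$ is voracious and $g_u(x)=-\log(1-e^{-x})$. The polygons are triangles with $m_u(a)=a_u$. Hence $\lambda=\pi^2/6$, and $p_c\sim\pi^2/(12\log n)$.

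\begin{proof}[Proof of Corollary~\ref{co:rect}]
Let $K$ be the neighbourhood. If $\ell_u$ contains $2k+1$ points of $K$, then $\alpha(u)=(\theta-|K\cap\HH_u|)_+=(\alpha+k-b)_+$; see~\cite{GG,DH}. Hence $\cS$ is finite, and $(0,\pm1)$ have difficulty $\beta:=\alpha+a-b>\alpha$. Every other direction has difficulty at most $\alpha$, with equality exactly for $\pm(1,-i)$ with $|i|\le a/b$. So the family is unbalanced with difficulty $\alpha$. It is voracious by~\cite[Proposition~1.2]{DH}, which states that this is so for every threshold model with a two-dimensional, convex, symmetric neighbourhood.

We claim that $\psi^-(s)=\psi^+(s)=(\beta-s)_+/(b+1)$. Note that $r=b$, that $\theta=(2a+1)b+\beta$, and that $\beta\le a$. A set of $\beta$ consecutive sites in a row fills that row, and each of the $b$ rows below it, upwards. This gives the upper bound on $\psi^+$.

For the lower bound, call $b+1$ consecutive rows \emph{heavy} for a set if they contain at least $\beta$ of its sites. A site in such a group of rows has only $(2a+1)b$ neighbours outside the group. So if the group is not heavy for $Z$, no new site in it is ever infected, and it is not heavy for $[Z]$. By the same count, if $Z$ disturbs row $j$ upwards, then rows $j,\dots,j+b$ are heavy for $[Z]$, and hence for $Z$. Therefore a set that disturbs $m\ge1$ rows upwards has at least $\beta\max\{1,m/(b+1)\}$ sites, and so has price at least $m(\beta-s)_+/(b+1)$. The same holds downwards. This proves the claim, and thus regularity.

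Finally, let $\alpha=1$ and $u=(1,-i)$ with $|i|\le a/b$. A site of $\ell_u(j)$, with $j\ge0$, is a helping set exactly when $K$ meets $\ell_u(j)$. So $c_u=N_u=a+|i|b+1$. The slope of $t(s)$ is therefore $\sum_{|i|\le a/b}(a+|i|b+1)^{-1}$ on $(1,2)$, and $(a+1)^{-1}$ on $(2,\infty)$. Integrating $(a-b+1-s)_+/(b+1)$ against $dt(s)$ gives the stated formula.
\end{proof}

As a check, in the anisotropic model every set that disturbs a row also fills it, and one finds $\psi^\pm(s)=(2-s)_+$ and $t(s)=(s-1)/3$. So $\lambda=1/6$, in agreement with~\cite{DvE}.

Three cases remain open. The first is that of non-voracious families, in which an infection may spread while filling only part of each line. The second is that of unbalanced families with $\lambda^-<\lambda^+$. In particular, we do not know the threshold for every unbalanced threshold model with a convex symmetric neighbourhood. The third is that of unbalanced families with infinitely many stable directions. When $(0,\pm1)$ are endpoints of stable arcs, the analysis of the Duarte model in~\cite{Duarte} suggests that a similar formula holds, with $s-\alpha$ in place of $s$ in the price of a family.

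\end{document}
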